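\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}
\newtheorem*{mainagain}{Theorem \ref{thm main}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\FP}{\mathtt{FP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Homological coherence does not imply coherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
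We construct a group of cohomological dimension two that is not finitely
presented, although each of its subgroups is of type $\FP$. Thus a homologically
coherent group need not be coherent. A variant shows that its integral group
ring need not be coherent either. The examples are Tarski monsters.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a non-zero commutative ring. A group $G$ is of \emph{type
$\FP_n(k)$} when the trivial module $k$ has a projective $kG$-resolution whose
terms of degree at most $n$ are finitely generated, and of \emph{type $\FP(k)$}
when it has a resolution of finite length by finitely generated projectives. We
omit $k$ when $k=\Z$. Bestvina and Brady \cite{BB} showed that a group of type
$\FP_2$, or even of type $\FP$, need not be finitely presented. This paper
settles the local form of the same problem.

One calls $G$ \emph{coherent} when all its finitely generated subgroups are
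finitely presented, and \emph{homologically coherent} when they are all of type
$\FP_2$. A ring is \emph{coherent} when all its finitely generated left ideals
are finitely presented. Homological coherence follows from coherence of $G$, and
also from coherence of $\Z G$. Hughes, Kielak, Kropholler and Leary \cite{HKKL}
drew attention to the two converse implications. The existence of a
homologically coherent group that is not coherent is also recorded as an open
problem by Jaikin-Zapirain and Linton \cite[Section~1.1]{JZL}, whose proof that
one-relator groups are coherent passes through homological coherence. The known
results all point towards equivalence.

\begin{thm}\label{known}
A finitely generated homologically coherent group $G$ is coherent in each of the
following cases:
\begin{enumerate}
\item $G$ is soluble \cite{BS}, or more generally elementary amenable \cite{HKKL};
\item $G$ is hyperbolic of cohomological dimension two \cite{Ger};
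\item $G$ acts on a tree with coherent vertex stabilisers \cite{JZL};
\item $G$ is virtually RFRS of rational cohomological dimension at most two \cite{FLS}.
\end{enumerate}
In the first case $\Z G$ is coherent, and in the last $\mathbb QG$ is coherent.
\end{thm}

We show that both converses fail in general. By a \emph{Tarski monster} we mean
an infinite simple group whose proper subgroups are all cyclic. The first such
groups were built by Ol'shanskii \cite{Ols79}, who later obtained them as direct
limits of hyperbolic groups \cite{Ols93}.

\begin{thm}\label{thm main}
Every non-elementary torsion-free hyperbolic group $\Gamma$ has quotients $G_A$,
$G_B$ and $G_C$ which are Tarski monsters, are not finitely presented, and
satisfy the following.
\begin{enumerate}
\item[(A)] $G_A$ is torsion-free and of type $\FP$. If $\Gamma$ has a finite
two-dimensional classifying space, then $G_A$ has cohomological dimension two.
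\item[(B)] $G_B$ is torsion-free and of type $\FP_2$, but is not of type
$\FP_3(k)$ for any $k$.
\item[(C)] $G_C$ is periodic and of type $\FP_2$.
\end{enumerate}
\end{thm}

Every subgroup of one of these groups is cyclic or is the whole group, so all
three are homologically coherent. Over a coherent ring, finitely presented
modules are of type $\FP_\infty$. Taking $\Gamma$ to be free, we obtain the
following.

\begin{cor}
There is an incoherent group of cohomological dimension two all of whose
subgroups are of type $\FP$. There is a homologically coherent group $G$ such
that $kG$ is incoherent for every non-zero commutative ring $k$.
\end{cor}

The two-dimensional group $G_A$ is perfect, so its Euler characteristic is
positive, and hence so is its second $L^2$-Betti number. Fisher, Linton and
S\'anchez-Peralta \cite{FLS} prove that this number vanishes for homologically
coherent virtually RFRS groups of dimension two; we see that their theorem does
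not extend to all groups of dimension two. The example also bears on Baer's
conjecture that $\Z G$ is Noetherian only for virtually polycyclic $G$. If $\Z G$
is Noetherian then every subgroup of $G$ is of type $\FP_\infty$, and $G_A$ shows
that this consequence alone does not make a group virtually polycyclic.

Our groups have the form $P/N$, where $P$ is hyperbolic and $N$ is perfect, or
in case (A) acyclic. Acyclic kernels were used to produce groups of type $\FP$
by Leary \cite{Lea}, and the idea of obtaining them by small cancellation is due
to Brown and Leary \cite{BL}. In those constructions the relators are designed
to have the right homology. Here we follow Ol'shanskii's scheme, in which the
relators are dictated by the subgroups that must be destroyed, so we need to
make \emph{any} given relator homologically redundant. We do this by finding a
surface that it bounds, and killing the fundamental group of the surface. The
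new relators are treated in the same way at the next stage.

The surfaces come from a fixed square complex $X^\circ$. We map congruence covers
of a right-angled pentagon to this complex by means of random colourings, leaving
one hole whose boundary reads the given relator. Random labellings of graphs of
logarithmic girth play a similar role in Gromov's work \cite{Gro}. The resulting
surface groups satisfy a small cancellation condition as long as certain paths in
$X^\circ$ remain geodesic and well separated in the ambient group. No single copy
of $X^\circ$ keeps this property throughout the construction. We therefore use
each copy only once, and among the relators it makes redundant are the ones that
define its successors.

\subsection*{Two questions}
Theorem~\ref{thm main} does not decide whether either of coherence of $G$ and
coherence of $\Z G$ implies the other. It suggests the following test case.

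\begin{qn}
Can $G_A$ be chosen so that $\Z G_A$ is coherent?
\end{qn}

Our groups are incoherent only because they are themselves not finitely
presented.

\begin{qn}
Is every finitely presented homologically coherent group coherent?
\end{qn}

\section{Small cancellation}

We need to kill quasiconvex subgroups of a hyperbolic group while keeping an
infinite set of words geodesic. Quotients of this kind are studied in
\cite{DG,Cou,DGO}; the preservation of quasiconvex subsets is the theme of
\cite{Min}, and control of homology that of \cite{FFS}. We prove the precise form
that we use, assuming only standard hyperbolic geometry \cite[III.H]{BH}.

Hyperbolic groups come with a finite generating set, and quotients carry its
image. We write $|g|$ for word length and $d$ for the word metric, and choose
$\delta\ge1$ so that geodesic triangles are $\delta$-thin. Two paths are
\emph{$D$-close} if their initial points are at most $D$ apart, and so are their
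terminal points. Two $D$-close geodesics $2\delta$-fellow travel outside the
$(D+2\delta)$-neighbourhoods of their ends. Consequently, an isometry moving both
ends of a geodesic by at most $D$ moves all its points by at most $3D+4\delta$.

\begin{dfn}
Let $\cH$ be the class of non-abelian hyperbolic groups that act on a
finite-dimensional contractible CW complex, freely away from the vertices, with
vertex stabilisers finite cyclic of odd order.
\end{dfn}

The class $\cH$ contains the non-elementary torsion-free hyperbolic groups and is
closed under free products.

\begin{lem}\label{elementary}
If $G\in\cH$, then every elementary subgroup of $G$ is cyclic. The centraliser
$E(g)$ of any $g\ne1$ is cyclic and malnormal, and is a vertex stabiliser if $g$
has finite order.
\end{lem}
\begin{proof}
By Smith theory an element of prime order has a non-empty connected fixed set,
which must be a single vertex. Hence the non-trivial vertex stabilisers $G_v$
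form a malnormal collection, and they are the centralisers of the non-trivial
elements of finite order. Let $F\neq1$ be a finite subgroup lying in no $G_v$. The
conjugates in $F$ of a non-trivial $F\cap G_v$ contain at least $|F|/2$
non-trivial elements, but not all of them. So there is a second such conjugacy
class of subgroups, for which there is no room. Thus finite subgroups are cyclic.
An infinite virtually cyclic subgroup has no non-trivial finite normal subgroup
and no involution, so it is cyclic. For $g$ of infinite order it follows that
$E(g)$ is the maximal elementary subgroup containing $g$, and is malnormal.
\end{proof}

For $Y\subseteq G$, a \emph{$Y$-segment} is a subsegment of a geodesic with both
ends in $Y$. Two subsets $Y$ and $Z$ \emph{overlap in length $L$} if some
$Y$-segment and some $Z$-segment, both of length at least $L$, are
$10\delta$-close. The absolute constant $\Lambda$ in the next definition is
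specified immediately after it.

\begin{dfn}
Let $G\in\cH$ and $\theta\ge4\delta$. A \emph{$\theta$-family} consists of
finitely many triples $(H_i,E_i,Y_i)$. Either $E_i\le G$ is infinite cyclic and
$H_i\le E_i$ has odd index, or $H_i=E_i\le G$ is the fundamental group of a closed
orientable hyperbolic surface. The set $Y_i\subseteq G$ is a non-empty finite
union of $E_i$-orbits. We require that
\begin{enumerate}
\item[(S1)] $Y_i$ is $\theta$-quasiconvex;
\item[(S2)] if $Y_i$ and $gY_j$ overlap in length $\theta$, then $i=j$ and $g\in E_i$;
\item[(S3)] $d(y,hy)\ge\Lambda\theta$ for all $y\in Y_i$ and $1\ne h\in H_i$.
\end{enumerate}
An element $u\in G$ is \emph{thin} if $\{1,u\}$ overlaps no $gY_i$ in length
$100\theta$.
\end{dfn}

Let $N$ be the normal closure of the $H_i$ and $\cY$ the set of translates of the
$Y_i$. For $Y=gY_i$ put $H_Y=gH_ig^{-1}$ and $E_Y=gE_ig^{-1}$; by (S2), $E_Y$ is
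the stabiliser of $Y$. Let $\pi_Y(x)$ be the set of points of $Y$ nearest to $x$,
and put $d_Y(B,B')=\diam(\pi_Y(B)\cup\pi_Y(B'))$. The usual properties of
projections to quasiconvex sets give an absolute constant $c\ge1$ such that (S1)
and (S2) imply the following, with $\eta=c\theta$, for all distinct
$Y,Z\in\cY$ and all $x,x'\in G$.
\begin{enumerate}
\item[(P1)] $\diam\pi_Y(Z)\le\eta$ and $d_Y(x,x')\le d(x,x')+\eta$. If $u$ is thin,
then $d_Y(x,xu)\le\eta$.
\item[(P2)] If $d_Y(x,x')>\eta$, then every geodesic from $x$ to $x'$ passes within
$\eta$ of each point of $\pi_Y(x)\cup\pi_Y(x')$.
\item[(P3)] If $d_Y(x,Z)>\eta$, then $d_Z(x,Y)\le\eta$.
\end{enumerate}
We set $\Lambda=1000c$, so that $\Lambda\theta=1000\eta$.

The next proof is the windmill argument of Dahmani, Guirardel and Osin
\cite{DGO}, phrased in terms of projections as in \cite{CMM,BDD}.

\begin{lem}\label{windmill}
The group $N$ is the free product of the groups $H_Y$, where $Y$ runs over a
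suitable set of representatives for $\cY/N$. For each $1\ne n\in N$ there are
$Y\in\cY$ and $1\ne h\in H_Y$ with $d_Y(h,n)\le22\eta$.
\end{lem}
\begin{proof}
For $\cW\subseteq\cY$ put $N_\cW=\langle H_Y:Y\in\cW\rangle$. Call $(B,\cW)$ a
\emph{windmill} if $1\in B\subseteq G$, both $B$ and $\cW$ are
$N_\cW$-invariant, the lemma holds with $N_\cW$ and $\cW$ in place of $N$ and
$\cY$, and $\diam\pi_Z(B)\le20\eta$ for all $Z\notin\cW$. The pair
$(\{1\},\varnothing)$ is a windmill. Given a windmill, put
\[
\cV=\{Y\notin\cW:\diam\pi_Y(B)\ge10\eta\},\qquad N'=N_{\cW\cup\cV},\qquad
\cW'=N'(\cW\cup\cV),
\]
and let $B'$ be the $1$-neighbourhood of $N'B$. We show that $(B',\cW')$ is a
windmill whose free product decomposition extends the given one. This suffices:
under iteration the sets $B$ exhaust $G$, so each $Y$, being unbounded,
eventually lies in $\cW$.

The group $N_\cW$ acts freely on $\cV$, since a stabiliser is torsion-free and
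preserves the finite set $\pi_Y(B)$. Form the abstract free product $\widehat N$ of
$N_\cW$ and of the groups $H_Y$, for $Y$ in a set of representatives for
$\cV/N_\cW$. Consider its Bass--Serre tree, for the star of groups with centre
$N_\cW$, and label the vertices equivariantly by translates of $B$ and of members
of $\cV$. A geodesic in the tree between vertices of the first kind reads
$B_0,Y_1,B_1,\dots,Y_r,B_r$, where $Y_j\ne Y_{j+1}$ and $B_j=h_jB_{j-1}$ with
$1\ne h_j\in H_{Y_j}$. By (S3), the projections of $B_{j-1}$ and $B_j$ to $Y_j$ are
at least $980\eta$ apart. Moreover,
\begin{equation}\label{adjacent}
\text{if $Z\ne Y_j$, then each of $B_{j-1}$, $B_j$ contains a point $y$ with }
d_Z(y,Y_j)\le\eta.
\end{equation}
Indeed, each of these sets has projection to $Y_j$ of diameter greater than
$2\eta$, so contains a point $y$ with $d_{Y_j}(y,Z)>\eta$, and (P3) applies.

Let $x\in B_0$ and $x'\in B_r$. We claim that $d_{Y_j}(x,B_{j-1})\le22\eta$ for all
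$j$. This is clear for $j=1$. If it holds for $j$, then since
$d_{Y_j}(B_j,Y_{j+1})\le21\eta$ by \eqref{adjacent}, we get
$d_{Y_j}(x,Y_{j+1})>\eta$. So $d_{Y_{j+1}}(x,Y_j)\le\eta$, and \eqref{adjacent}
gives the claim for $j+1$. Symmetrically $d_{Y_j}(x',B_j)\le22\eta$, and therefore
$d_{Y_j}(x,x')>900\eta$.

For $n\in\widehat N\smallsetminus N_\cW$, apply this to the geodesic from the base
vertex to its translate by $n$, with $x=1$ and $x'$ the image of $n$. We find that
$x'\ne1$, so $\widehat N=N'$. As $h_1\in B_1$, we also find that
$d_{Y_1}(h_1,n)\le22\eta$. Distinct free factors are not conjugate, so they
correspond to distinct $N'$-orbits.

Finally let $Z\notin\cW'$, so that $\diam\pi_Z(B_j)<10\eta$ for all $j$. For each $j$,
one of $d_{Y_j}(x,Z)$ and $d_{Y_j}(x',Z)$ exceeds $\eta$. By (P3), every term of the
sequence $x,Y_1,\dots,Y_r,x'$ is at $d_Z$-distance at most $\eta$ from $x$ or from
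$x'$. By \eqref{adjacent}, consecutive terms are at $d_Z$-distance at most $12\eta$.
Hence $d_Z(x,x')\le14\eta$, and (P1) gives $\diam\pi_Z(B')\le18\eta$.
\end{proof}

\begin{prop}\label{quotient}
For any $\theta$-family, the quotient $\overline G=G/N$ has the following
properties.
\begin{enumerate}
\item Thin elements are shortest in their $N$-cosets.
\item Let $u,v$ be thin, let $k,k'$ be shortest in their $N$-cosets, and let
$|v|\ge|k|+|k'|+\Lambda\theta$. If $u=kvk'$ holds in $\overline G$, then it holds in $G$.
\item $\overline G\in\cH$. If $g\ne1$ has finite order, then $E(g)$ maps
isomorphically onto $E(\bar g)$.
\item Suppose that $H_i=E_i$ for all $i$. Then
$\HH_p(N)=\bigoplus_i\Z\overline G\otimes_\Z\HH_p(H_i)$ for $p\ge1$. If $G$ is
torsion-free, so is $\overline G$. If $0<|g|\le\theta$, then $E(\bar g)$ is the
image of $E(g)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $k$ be shortest in its coset, and let $x\in G$, $p\in Y$ and $1\ne h\in H_Y$. We
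observe that $\pi_Y(x)$ and $\pi_Y(xk)$ cannot lie within $30\eta$ of $p$ and $hp$
respectively. Otherwise, by (P2), a geodesic from $x$ to $xk$ would contain two
points more than $900\eta$ apart whose images in $\overline G$ are at most $62\eta$
apart.

For (1), let $u$ be thin and $k$ shortest in $uN$. If $n=ku^{-1}\ne1$, take $Y$ and
$h$ from Lemma~\ref{windmill}. Then $d_Y(k,h)\le23\eta$, which contradicts the
observation for $x=1$ and $p\in\pi_Y(1)$.

For (2), suppose that $n=kvk'u^{-1}\ne1$ and take $Y$ and $h$ as before. We have
$d_Y(k,kv)\le\eta$ and $d_Y(kvk',h)\le23\eta$. If $d_Y(kv,kvk')\le\eta$ we contradict
the observation for $k$, and if $d_Y(1,k)\le\eta$ we contradict it for $k'$. In the
remaining case, (P2) shows that $k$ and $kv$ lie within $|k|+\eta$ and $|k'|+\eta$ of
their respective projections. Then $|v|\le|k|+|k'|+3\eta$, a contradiction.

To see that $\overline G$ is hyperbolic, add finite generating sets of the $H_i$ as
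relators to a finite presentation of $G$. Let $w$ be a non-empty word that is
trivial in $\overline G$. If $w$ is not a $9\delta$-local geodesic in $G$, it can be
shortened using boundedly many relators. Otherwise it represents some
$1\ne n\in N$, and a geodesic from $1$ to $n$ lies in its $3\delta$-neighbourhood
\cite[III.H.1.13]{BH}. By Lemma~\ref{windmill} and (P2), $w$ has vertices within
$25\eta$ of points $p$ and $hp$, where $p\in Y$ and $1\ne h\in H_Y$. The subword
between them has length $s\ge950\eta$, and equals $k\,p^{-1}h^{\pm1}p\,k'$ in $G$, with
$|k|,|k'|\le25\eta$. The element $p^{-1}hp$ lies in one of finitely many conjugates of
the quasiconvex subgroups $H_i$. So the subword can be replaced by $kk'$ using a
number of relators linear in $s$, and hence linear in the loss of length. This
gives a linear isoperimetric inequality.

Let $Z$ be a complex witnessing $G\in\cH$. The group $N$ is torsion-free, so $Z/N$ is
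a classifying space for it. Each $E_Y$ acts freely on a line or a plane $Z_Y$. Choose
maps $Z_Y\to Z$ equivariantly, and for each orbit in $\cY/N$ attach the cone on
$Z_Y/H_Y$ to $Z/N$. By Lemma~\ref{windmill} the result is simply connected and
acyclic, hence contractible. A free factor is its own normaliser, so
$E_Y\cap N=H_Y$. Thus $\overline G$ acts freely away from the vertices, the old vertex
stabilisers are unchanged, and the new ones are the groups $E_Y/H_Y$. Commutators of
generators are thin, so $\overline G$ is non-abelian by (1). This proves (3) and the
first two assertions of (4).

For the last assertion we may assume that $g$ has infinite order. We claim that
every $g^n$ is thin. Since $g$ moves $1$ and $g^n$ by at most $\theta$, it moves every
point of a geodesic between them by at most $4\theta$. If $g^n$ were not thin, $g$ would
move both ends of some $Y$-segment of length at least $100\theta$ by at most $9\theta$.
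Then $g\in H_Y$ by (S2), and $g$ moves a point of $Y$ by at most $11\theta$, contrary to
(S3). So the claim holds. If $k$ is shortest in its coset and $\bar k$ commutes with
$\bar g$, then (2) gives $g^n=kg^nk^{-1}$ for large $n$, and so $k\in E(g)$.
\end{proof}

A \emph{language} is a set $\cL$ of geodesic words closed under subwords and
inverses. It \emph{avoids} an element $g$ of infinite order if, for every $C$, only
finitely many powers of $g$ have the form $kuk'$ with $u\in\cL$ and $|k|,|k'|\le C$.
The relators below are of the kind used in \cite{Ols93}.

\begin{lem}\label{relators}
Let $\cL$ be a language in $G\in\cH$. In each of the following situations there are
$\theta$-families of the stated form, with $\theta$ arbitrarily large, for which every
element of $\cL$ is thin.
\begin{enumerate}
\item Suppose that $\cL$ avoids $g$. The family has one member, with $E_1=E(g)$.
\item Let finitely many triples $(a_i,b_i,c_i)$ and positive integers $\nu_i$ be
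given, where $\cL$ avoids $a_i$ and $b_i,c_i\notin E(a_i)$. Suppose that for $i\ne i'$
either $E(a_i)$ and $E(a_{i'})$ are not conjugate, or $a_i=a_{i'}$ and
$\nu_i\ne\nu_{i'}$. The family has $H_i=E_i=\langle r_i\rangle$, where for suitable
$t,n\geqslant1$
\[
r_i=c_i\,a_i^{e_{i1}}\,b_i\,a_i^{e_{i2}}\cdots b_i\,a_i^{e_{it}},\qquad
e_{ij}=n(\nu_it+j).
\]
\end{enumerate}
\end{lem}
\begin{proof}
For (1), take $Y_1=E(g)$. This subgroup is quasiconvex and malnormal, so (S1), (S2)
and thinness hold for all large $\theta$. Then (S3) holds for every subgroup $H_1$ of
large odd index.

For (2), let $Y_i$ be the vertex set of the bi-infinite path through $1$ that reads
$r_i$ periodically. Call the subpaths reading $a_i^{e_{ij}}$ \emph{blocks}. The distance
between the ends of a block lies between $nt/C$ and $Cnt$, for a constant $C$
independent of $n$ and $t$. Fix $t\ge20C^2\Lambda$, put $\theta=10Cnt$, and let
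$n\to\infty$; `bounded' will mean bounded independently of $n$.

Each block runs along a coset of $E(a_i)$, and consecutive blocks run along distinct
cosets. The distinct groups among the $E(a_i)$ form a malnormal collection, so two
distinct cosets fellow travel only for a bounded length. Hence the Gromov products
between consecutive blocks are bounded, and for large $n$ the paths are quasigeodesics
with bounded constants, losing a bounded amount of length at each corner. This gives
(S1) and (S3). A word of $\cL$ that is not thin has a subword boundedly close to a whole
block, which is impossible for large $n$.

Suppose that $Y_i$ and $gY_{i'}$ overlap in length $\theta$. Take consecutive blocks
$\beta,\beta'$ of $Y_i$ in the middle of the overlap. Each fellow travels a block of
$gY_{i'}$ for a length tending to infinity, and so runs along the same coset as that
block. The neighbours of either block run along other cosets, so the matched blocks have
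the same pair of ends up to bounded error. Thus $a_i=a_{i'}$, and the exponents differ by
a bounded amount, so they are equal. Therefore $i=i'$, and after multiplying $g$ on the
right by a power of $r_i$ we may assume that $\beta$ is matched with $g\beta$. Now $g$
stabilises the coset of $\beta$, and does not reverse it since its stabiliser is cyclic.
So $\beta'$ is matched with $g\beta'$, and $g$ stabilises a second coset. By malnormality
$g=1$, which proves (S2).
\end{proof}

\section{Seeds}

Fix once and for all an integer $q\ge\exp(10^8\Lambda)$, and let
$V=\{0,1,\dots,2q\}$ be the set of \emph{colours}. \emph{Types} are indices modulo
$5$, and
\[
W=\langle s_1,\dots,s_5\mid s_i^2,\ [s_i,s_{i+1}]\rangle
\]
is the reflection group of the right-angled pentagon.

Let $CV$ be the cone on $V$, a star with centre $\bullet$. Let $X\subset(CV)^5$ consist
of the points for which the set of coordinates lying outside $V$ is contained in some
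$\{i,i+1\}$. This finite square complex is a standard quotient of a right-angled
building; see \cite[Chapter~18]{Dav}. Its vertices are the \emph{chambers} $c\in V^5$,
the \emph{panels}, which have one coordinate $\bullet$, and the \emph{corners}, which have
two. Their links are respectively a $5$-cycle with vertices the types, $K_{2,|V|}$ and
$K_{|V|,|V|}$. So $X$ and all its subcomplexes are non-positively curved.

Let $X^\circ$ be obtained from $X$ by deleting the open star of the panel
$(0,\bullet,0,0,0)$. The chambers adjacent to this panel are called \emph{singular}. Let
$Q$ be the fundamental group of the space obtained from $X^\circ$ by identifying all
chambers. It is the free product of $\pi_1(X^\circ)$ and a free group.

A \emph{step of type $i$} is a path of length two between chambers that differ exactly in
coordinate $i$. A \emph{gallery} is a concatenation of steps; its length is the number of
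steps, and it is \emph{reduced} if its sequence of types is a reduced word in $W$. Two
consecutive steps of types $i$ and $i\pm1$ can be replaced by the two steps that make the
same changes in the other order. Galleries related by such moves are \emph{shuffles} of
each other. A gallery is \emph{admissible} if it is reduced and none of its shuffles
contains a singular chamber. Subgalleries and inverses of admissible galleries are
admissible.

Let $K=(CV\times V)\cup(V\times CV)$, a graph with coordinates $(c_1,c_3)$. We use the two
immersed loops in $K$ given by
\begin{align*}
a&:\ (2,2),(1,2),(1,1),(0,1),(0,0),(1,0),(1,1),(2,1),(2,2),\\
b&:\ (2,2),(1,2),(1,1),(2,1),(2,2).
\end{align*}
The embeddings of $K$ in $X^\circ$ sending $(c_1,c_3)$ to $(c_1,2,c_3,0,0)$ and to
$(c_1,1,c_3,0,0)$ are denoted by $\varphi_1$ and $\varphi_2$, as are the induced
homomorphisms $\pi_1(K)\to Q$.

\begin{lem}\label{Q}
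The group $Q$ is hyperbolic, has a finite two-dimensional classifying space, and is
generated by the steps lying in $X^\circ$. We have $\varphi_i(b)\notin E(\varphi_i(a))$, and
the subgroups $E(\varphi_1(a))$ and $E(\varphi_2(a))$ are not conjugate.
\end{lem}
\begin{proof}
Every square contains a chamber, and the link of a chamber has no cycle of length $2\pi$.
So the universal cover of $X^\circ$ is a CAT(0) complex without flat planes, and is
hyperbolic \cite[III.H.1.5]{BH}. The links of corners in $X^\circ$ are connected, so edge
paths can be pushed off the corners, and the steps generate.

The graphs $\varphi_i(K)$ are locally convex, so each $\varphi_i$ is injective on $\pi_1(K)$,
where $a$ and $b$ do not commute. If powers of $\varphi_1(a)$ and $\varphi_2(a)$ were
conjugate, then two lifts of these disjoint closed geodesics would bound a flat strip of
positive width. But $\varphi_1(a)$ passes through a singular chamber, using the directions $1$
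and $3$. The link of this chamber in $X^\circ$ is the path $3,4,5,1$, so it contains no path
of length $\pi$ between these directions.
\end{proof}

To compare galleries we map $Q$ to a graph product, in the manner of Haglund and Wise
\cite{HW}. Let $A$ be the graph product of five copies $A_i$ of the free group on $V^3$, in
which $A_i$ commutes with $A_{i+1}$. Write $\|\cdot\|$ for syllable length. For a chamber $c$
let $[c]_i\in A_i$ be the generator $(c_{i-2},c_i,c_{i+2})$. The \emph{letter} of a step of
type $i$ from $c$ to $c'$ is $[c]_i^{-1}[c']_i$; it determines $i$, $[c]_i$ and $[c']_i$. Let
$\lambda(u)$ be the product of the letters of a gallery $u$. Since $[c]_i$ does not involve
$c_{i\pm1}$, a shuffle just commutes letters, and $\lambda$ defines a homomorphism $Q\to A$. By
the normal form theorem for graph products \cite{Gre}, if $u$ is reduced then
$\|\lambda(u)\|$ is the length of $u$.

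\begin{lem}\label{common}
Let $u,v$ be reduced galleries with $\lambda(u)=\kappa\lambda(v)\kappa'$, where
$\|\kappa\|,\|\kappa'\|\le D$. Then some shuffles of $u$ and $v$ contain subgalleries with the
same sequence of letters, which omit at most $2D$ steps of $u$ and at most $2D$ steps of $v$.
\end{lem}
\begin{proof}
By the normal form theorem, multiplying a reduced word on one side by a syllable has the
effect, after shuffling, of adding, altering or deleting one syllable at that end. Perform the
at most $2D$ multiplications in turn. By induction, the syllables of $\lambda(v)$ that have not
been altered or deleted form a subword of a shuffle of $\lambda(v)$, and also of a shuffle of
the current word.
\end{proof}

\begin{dfn}
A \emph{seed} in $G\in\cH$ is a homomorphism $\sigma\colon Q\to G$ that sends steps to
generators or their inverses. A finite family of seeds is \emph{faithful} if it satisfies the
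following.
\begin{enumerate}
\item[(F1)] For each member $\sigma$ and each admissible $u$, the word $\sigma(u)$ is geodesic.
\item[(F2)] For every $D$ there is $L$ with this property. Let $\sigma,\sigma'$ be members, let
$u,v$ be admissible with $u$ of length at least $L$, and suppose that $\sigma(u)=k\sigma'(v)k'$
with $|k|,|k'|\le D$. Then $\sigma$ and $\sigma'$ are the same member, and
$\lambda(u)=\kappa\lambda(v)\kappa'$ with $\|\kappa\|,\|\kappa'\|\le D$.
\end{enumerate}
The words $\sigma(u)$ with $u$ admissible then form a language $\cL_\sigma$. We say that
$\sigma$ \emph{avoids} $g$ if $\cL_\sigma$ does.
\end{dfn}

\begin{lem}\label{seeds}
Let $\cS$ be a faithful family of seeds in $G\in\cH$.
\begin{enumerate}
\item Each element of infinite order is avoided by all but at most one member of $\cS$.
\item If the words of $\cL_\sigma$ are thin with respect to some $\theta$-family for all
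$\sigma\in\cS$, then $\cS$ remains faithful in the quotient.
\item In $G*Q$, generated by the generators of $G$ and the steps, $\cS$ and the inclusion
$\iota$ of $Q$ together form a faithful family. All its members avoid $\varphi_1(a)$ and
$\varphi_2(a)$. An element of $G$ of infinite order is avoided by $\iota$, and by each member of
$\cS$ that avoids it in $G$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $\sigma$ does not avoid $g$. Since $\langle g\rangle$ is a quasigeodesic,
passing to inverses and subwords shows that \emph{every} positive power of $g$ has the form
$k\sigma(u)k'$ with $u$ admissible and $|k|,|k'|$ bounded. By (F2) this cannot happen for two
different members.

(2) Conditions (F1) and (F2) are preserved by parts (1) and (2) of Proposition~\ref{quotient}.

(3) Use the retractions onto $G$ and $Q$, and the homomorphism $\lambda\colon G*Q\to A$ killing
$G$. None of these increases length. Statements that involve only members of $\cS$ and elements
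of $G$ follow by retracting to $G$. Conditions (F1) and (F2) for $\iota$, including the case of
(F2) in which only one of the two seeds is $\iota$, follow by applying $\lambda$. Retracting to
$G$ shows that $\iota$ avoids the elements of $G$, and retracting to $Q$ shows that members of
$\cS$ avoid $\varphi_i(a)$.

Finally, suppose that $\varphi_i(a)^p=kuk'$ with $u$ admissible, $|k|,|k'|\le C$ and $|p|$ large.
The gallery $\varphi_i(a)^p$ has no non-trivial shuffles. By Lemma~\ref{common}, some shuffle of
$u$ has two consecutive steps with the same letters as the steps of $\varphi_i(a)^p$ into and out
of its singular chamber. These have types $1$ and $3$, so together they record the coordinates
$1,3,4,5$ of the chamber between them. That chamber is therefore singular, a contradiction.
\end{proof}

\section{Coloured surfaces}

Let $\omega_1,\dots,\omega_5$ be a basis of $\Z^5$ and put
$\alpha_i=\omega_i-\omega_{i+2}-\omega_{i-2}$. The transition matrix is symmetric of determinant
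$-1$, so there is a unimodular symmetric form for which $(\alpha_i)$ and $(\omega_i)$ are dual
bases. The formula $s_iv=v-2(v,\alpha_i)\alpha_i$ defines the Tits representation of $W$. It is
faithful, and the stabiliser of $\omega_i$ is $\langle s_j:j\ne i\rangle$
\cite[Appendix~D]{Dav}. Let
$\varepsilon=(\varepsilon_1,\dots,\varepsilon_5)\colon W\to(\Z/2)^5$ be the abelianisation map.

For a large prime $m$, let $\Pi\le W$ consist of the elements of $\ker\varepsilon$ that act
trivially modulo $m$. The Cayley graph of $W$, with its commutation squares filled in, is a plane
on which $\Pi$ acts freely and preserving orientation. The quotient $S$ is a closed orientable
surface with vertex set $W/\Pi$, which has at most $32m^{25}$ elements. A path in $S$ is
\emph{reduced} if it lifts to a geodesic in $W$. Put
\[
R=\lfloor\tfrac12\log m\rfloor,\qquad \ell=12\lfloor R/(10^5\Lambda)\rfloor.
\]

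The \emph{$i$-region} of a vertex $g$ is the triple
$(i,\ g\omega_i\bmod m,\ \varepsilon_i(g))$. Crossing an edge of type $i$ changes the $i$-region
and no other; we call these two $i$-regions the \emph{sides} of the edge. For large $m$ we have
the following.
\begin{enumerate}
\item[(R1)] Non-trivial elements of $\Pi$ move every vertex of $W$ by more than $R$. A reduced
path of length at most $R$ never returns to a region it has left.
\item[(R2)] If $\gamma\in W/\Pi$ has $\varepsilon(\gamma)=0$ and fixes a hyperplane of
$(\Z/m)^5$ pointwise, then $\gamma=1$.
\end{enumerate}
For (R1), note that if $|g|\le R$ then the entries of $g-1$ in the basis $(\omega_i)$ are at most
$5^R+1<m$ in absolute value. For (R2), a non-trivial isometry of a non-degenerate symmetric form in
odd characteristic that fixes a hyperplane is a reflection, whereas $\det\gamma=1$.

A \emph{colouring} of $S$ assigns to each region a colour whose parity is the last entry of the
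region. It sends each vertex to a chamber, namely the list of colours of its five regions, and each
edge to a step of the same type. So paths are sent to galleries, compatibly with shuffles.

Let $w$ be a non-empty positive word in $a$ and $b$, regarded as a loop of $n$ steps in $K$. Let
$d_0=1$, $d_1=s_1$, $d_2=s_1s_3$, \dots, $d_n$ be the vertices of the path of length $n$ with
alternating types $1,3$. The \emph{ladder} is the strip of $n$ squares between this path and the
parallel path through the $d_rs_2$. For large $m$ it is an embedded disc in $S$. Its edges of type
$2$ are its \emph{rungs}.

\begin{lem}\label{colouring}
Let $w_1,\dots,w_k$ be non-empty positive words in $a$ and $b$. For every sufficiently large prime
$m$ there are colourings of $k$ copies $S_1,\dots,S_k$ of $S$ such that:
\begin{enumerate}
\item the two long sides of the ladder for $w_j$ in $S_j$ are sent to $\varphi_1(w_j)$ and
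$\varphi_2(w_j)$, and no vertex off this ladder is sent to a singular chamber;
\item two reduced paths of length $\ell$ with the same sequence of letters start at equal or
adjacent vertices of the same copy.
\end{enumerate}
\end{lem}
\begin{proof}
Prescribe the colours of the regions of the vertices of the ladders as (1) demands. The parities are
correct, and (R1) shows that there is no conflict. The number $C$ of prescribed regions does not
depend on $m$. Give every other region of every copy a random colour, independently and uniformly
among the $q$ non-zero colours of the correct parity.

Let $g$ be sent to a singular chamber. Its regions of types $1,3,4,5$ have colour $0$, so they are
prescribed. Thus $g$ shares its regions of types $4$ and $5$ with all the $d_r$, its $1$-region with
some $d=d_r$, and its $3$-region with some $d'=d_{r'}$. Then
$(d\omega_1,d'\omega_3)\equiv(\omega_1,\omega_3)$ modulo $m$, and for large $m$ this is an equality
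of integers. An induction gives
\[
\omega_3-(s_1s_3)^p\omega_3=2p(p+1)\alpha_1+2p^2\alpha_3\qquad(p\in\Z).
\]
Writing $d^{-1}d'\in(s_1s_3)^p\langle s_1\rangle$, we conclude that $p\in\{0,-1\}$. So the edges
$d\langle s_3\rangle$ and $d'\langle s_1\rangle$ of the line $\langle s_1,s_3\rangle$ share a vertex
$d''$. It lies between $d$ and $d'$, hence on the ladder, and has the same regions of types
$1,3,4,5$ as $g$. One of $d''^{-1}g$ and $d''^{-1}gs_2$ satisfies the hypotheses of (R2), so $g$ lies
on the ladder. Thus (1) always holds.

Now consider two reduced paths of length $\ell$ with the same types, starting at vertices $g$ and $h$
that are neither equal nor adjacent. We bound the probability that they have the same letters.
Suppose that this probability is positive. We claim that among any two consecutive edges of the first
path, at least one has a side that differs from the corresponding side for the second path.

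This is clear if the paths lie in different copies, so suppose that they lie in the same copy. If the
type $i$ occurs, then $\varepsilon(g)$ and $\varepsilon(h)$ agree in the coordinates $i$ and $i\pm2$.
At least two types occur. So either $\varepsilon(g)=\varepsilon(h)$, or they differ in a single
coordinate $j$ and only the types $j\pm1$ occur. In the latter case we replace $h$ by $hs_j$, which
does not change the sides of the edges of the second path. We may therefore assume that $g\ne h$ and
$\varepsilon(g)=\varepsilon(h)$. Suppose that the claim fails for consecutive edges of types $i\ne i'$,
whose common vertices on the two paths are $g'$ and $h'$. Then $\gamma=g'^{-1}h'$ fixes $\omega_i$,
$s_i\omega_i$, $\omega_{i'}$ and $s_{i'}\omega_{i'}$ modulo $m$. So it fixes
$\omega_i,\alpha_i,\omega_{i'},\alpha_{i'}$, which are linearly independent. As $\gamma$ is conjugate
to $g^{-1}h$, this contradicts (R2), and the claim follows.

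By (R1), a region is a side of at most two edges of either path. So equality of letters forces
equality of colours on at least $\ell/4$ pairs of distinct regions, where each region occurs at most
once as a first member and at most once as a second member. At least $\ell/12$ of these pairs are
mutually disjoint, and at most $C$ of those involve a prescribed region. The probability is therefore
at most $q^{C-\ell/12}$. Summing over all pairs of paths, (2) fails with probability at most
\[
(32km^{25})^2\,5^\ell\,q^{C-\ell/12}.
\]
For large $m$ we have $\log m\le10^5\Lambda\ell$. Since $q\ge\exp(10^8\Lambda)$, this bound tends to
$0$.
\end{proof}

\begin{dfn}
Let $P\to G$ be an epimorphism with kernel $N$. A seed $\sigma$ in $G$ is \emph{certified over $P$} if
it lifts to a homomorphism $\tilde\sigma\colon Q\to P/[N,N]$ such that every element of $P/[N,N]$
equals $\tilde\sigma\varphi_1(w)$ for some non-empty positive word $w$ in $a,b$ with
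$\tilde\sigma\varphi_2(w)=1$.
\end{dfn}

A certified seed remains certified in every quotient of $G$. The next proposition is the heart of the
paper.

\begin{prop}\label{surfaces}
Let $G=P/N\in\cH$, let $\{\sigma\}\sqcup\cS$ be a faithful family of seeds in $G$, and suppose that
$\sigma$ is certified over $P$. Let $z_1,\dots,z_k\in\HH_1(N)$. Then for arbitrarily large $\theta$
there is a $\theta$-family of surface groups $H_1,\dots,H_k$, with normal closure $J$, such that:
\begin{enumerate}
\item the words of $\cL_{\sigma'}$ are thin for all $\sigma'\in\cS$;
\item the transgression $\HH_2(J)\to\HH_1(N)_J$ sends a fundamental class of $H_j$ to the image of
$z_j$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $w_j$ with $\tilde\sigma\varphi_1(w_j)=z_j$ and $\tilde\sigma\varphi_2(w_j)=1$, and colour
$S_1,\dots,S_k$ as in Lemma~\ref{colouring}. Throughout, $m$ is large, and `bounded' and $O(1)$ mean
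bounded independently of $m$. Put $D=20\delta$ and $\theta=1000\ell$, so that $\Lambda\theta\le R/3$.

\emph{Step 1: the subgroups.}
The two end rungs of the ladder in $S_j$ are sent to the same step $e$, which joins non-singular
chambers. By Lemma~\ref{colouring}(1), every edge other than an inner rung is sent to a step in
$X^\circ$. Label such an edge by the image of its step under $\tilde\sigma$. The boundary of each square
outside the ladder is null-homotopic in $X^\circ$, so it has trivial label. The boundary of the ladder
has label
\[
\tilde\sigma\bigl(\varphi_1(w_j)\,e\,\varphi_2(w_j)^{-1}e^{-1}\bigr)=z_j,
\]
which is trivial in $G$. Project the labels to $G$. There is then a unique way to label the inner rungs
by elements of $G$ so that all squares have trivial label, and these labels do not depend on $m$.
Reading labels along paths from $1$ defines a homomorphism $\rho_j\colon\Pi\to G$ and a
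$\rho_j$-equivariant map $f_j\colon W\to G$ with bounded Lipschitz constant. Put $H_j=\rho_j(\Pi)$ and
$Y_j=f_j(W)$.

On the complement of the open ladder, $\rho_j$ lifts to $P/[N,N]$. So standard generators of $\Pi$ have
lifts whose product of commutators is $z_j^{\pm1}$. By Hopf's formula this is assertion (2).

\emph{Step 2: clean segments.}
Call a geodesic segment $\alpha$ in $W$ \emph{clean} (for the index $j$) if no geodesic with the same
ends meets a lift of the ladder of $S_j$. Its gallery is then admissible, so $f_j(\alpha)$ is a geodesic
by (F1). We claim the following.
\begin{itemize}
\item[$(\dagger)$] Let $\alpha,\beta$ be clean segments for $j,j'$, of length at least $2\ell$, and let
$f_j(\alpha)$ be $D$-close to a translate of $f_{j'}(\beta)$. Then $j=j'$, and some element of $\Pi$
takes the initial vertex of $\beta$ to within $4D+1$ of that of $\alpha$. In particular, the distance
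between these initial vertices does not lie in $[\ell,R/2]$.
\end{itemize}
Indeed, by (F2) and Lemma~\ref{common} there are reduced paths of length $\ell$ with the same letters
that start within $2D$ of the two initial vertices. Now apply Lemma~\ref{colouring}(2). The last
sentence follows from (R1).

\emph{Step 3: conditions (S1) and (S3).}
Let $\gamma$ be a geodesic from $x$ to $y$ in $W$. The lifts of the ladder have bounded diameter and are
at least $R-O(1)$ apart. Since $W$ is hyperbolic, a segment that stays outside a fixed neighbourhood of
them is clean. Thus $\gamma$ consists of clean pieces and \emph{junctions} of bounded length, and a clean
piece between two junctions has length at least $R/2$.

Consider the images of the two clean pieces at a junction, parametrised away from it. If their Gromov
product at the junction exceeded $5\ell$, they would contain $D$-close subsegments running from time
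$\ell+O(1)$ to time $4\ell+O(1)$. The corresponding initial vertices are $2\ell+O(1)$ apart on $\gamma$,
contradicting $(\dagger)$. So $f_j(\gamma)$ is, up to bounded jumps, a broken geodesic whose Gromov
products are at most $5\ell$ and whose inner pieces have length at least $R/2>1000\ell$. By the standard
estimate for broken geodesics, it lies at Hausdorff distance at most $7\ell$ from any geodesic with the
same ends, and
\[
d(f_j(x),f_j(y))\ge\tfrac12d(x,y)-20\ell.
\]
This gives (S1). With (R1), it shows that $\rho_j$ is injective and that non-trivial elements of $H_j$
move the points of $Y_j$ by at least $R/3$, which gives (S3). It also shows that a $Y_j$-segment of length
$\theta$ passes near at most one junction, and $2\delta$-fellow travels images of clean pieces outside an
interval of length $40\ell$.

In particular, a word of $\cL_{\sigma'}$ that is not thin has a subword $D$-close to a translate of the
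image of a clean segment of length $\ell$. For $\sigma'\in\cS$ this contradicts (F2). So assertion (1)
holds.

\emph{Step 4: condition (S2).}
Suppose that $Y_j$ and $gY_{j'}$ overlap in length $\theta$. By Step~3 there are clean segments
$\alpha,\beta$ of length $100\ell+O(1)$ such that $f_j(\alpha)$ and $gf_{j'}(\beta)$ are $D$-close. By
$(\dagger)$ we have $j=j'$. After translating $\beta$ by $\Pi$, and changing $g$ within $gH_j$, the initial
vertices of $\alpha$ and $\beta$ are within $4D+1$ of each other. We must show that now $g=1$.

Apply $(\dagger)$ to the reversed segments. The element of $\Pi$ that it provides moves the terminal vertex
of $\beta$ by at most $200\ell+O(1)<R$, so it is trivial. Hence $\alpha$ and $\beta$ are boundedly close. It
follows that $g$ moves the ends of the geodesic $f_j(\beta)$, and so all its points, by a bounded amount.

Translate this geodesic so that it starts at $1$, conjugating $g$ accordingly. For each of its vertices $z$,
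the elements $g$ and $z^{-1}gz$ lie in a finite set independent of $m$. So if $g\ne1$, the geodesic lies in a
bounded neighbourhood of $E(g)$, for which there are only finitely many possibilities. As $\ell\to\infty$, the
group $E(g)$ must be infinite cyclic. One of its elements then takes the part of the geodesic with parameters
in $[\ell,9\ell]$ boundedly close to the part with parameters in $[11\ell,19\ell]$. Trimming the ends, we get
two subsegments of $\beta$ that satisfy the hypothesis of $(\dagger)$ and whose initial vertices are
$10\ell+O(1)$ apart. This is a contradiction, so $g=1$.
\end{proof}

\section{Monsters}

We first show how to destroy a subgroup and plant new seeds while keeping the old ones. Say that a
homomorphism \emph{preserves the centraliser} of $g$ if it maps it onto the centraliser of the image of $g$.

\begin{prop}\label{renewal}
Let $G\in\cH$, let $M\le G$ be non-elementary, and let $\cS$ be a faithful family of seeds, all of which avoid
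some element $g\in M$ of infinite order. There is an epimorphism $G\to G'\in\cH$, with kernel $J$, such that:
\begin{enumerate}
\item $M$ maps onto $G'$;
\item for a suitable generating set, $G'$ has a faithful family consisting of the image of $\cS$ and three new
seeds, each of which is certified over $G'$;
\item $\HH_1(J)$ is a free $\Z G'$-module, and $\HH_p(J)=0$ for $p\ge2$;
\item if $G$ is torsion-free, or has a finite two-dimensional classifying space, then the same holds for $G'$;
\item the centralisers of all elements of finite order, and of any given finite set of elements, are preserved.
\end{enumerate}
\end{prop}
\begin{proof}
Let $G^*=G*Q*Q*Q$, and let the new seeds be the three inclusions of $Q$. By Lemma~\ref{seeds}(3), together with
$\cS$ they form a faithful family. All its members avoid $g$ and the six elements $\sigma\varphi_i(a)$ with
$\sigma$ new. By Lemma~\ref{Q}, the centralisers of these seven elements are pairwise non-conjugate.

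Let $U$ be a finite symmetric generating set of $G$. Choose a finite two-dimensional classifying space with one
vertex for $Q*Q*Q$, and let $T$ be the set of generators given by its edges. Pick
$h\in M\smallsetminus E(g)$. For each $s\in U\sqcup T$ pick $h_s\in\{1,h\}$ with $s^{-1}h_s\notin E(g)$, and pick
distinct positive integers $\nu_s$. Put $e_{sj}=n(\nu_st+j)$ and $w_s=ba^{e_{s1}}\cdots ba^{e_{st}}$. By
Lemma~\ref{relators}(2), for suitable $t$ and $n$ the relators
\begin{align*}
&s^{-1}h_s\,g^{e_{s1}}\,h\,g^{e_{s2}}\cdots h\,g^{e_{st}}&&(s\in U\sqcup T),\\
&s^{-1}\,\sigma\varphi_1(w_s)\quad\text{and}\quad\sigma\varphi_2(w_s)&&(s\in U,\ \sigma\text{ new})
\end{align*}
form a $\theta$-family, with $\theta$ as large as we wish, for which the languages of all the seeds are thin. Let
$G'$ be the quotient of $G^*$. The relators in the first row show that $M$, and hence $G$, maps onto $G'$. Those in
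the second row show that the new seeds are certified over $G'$, as one sees by concatenating the words $w_s$.
Faithfulness follows from Lemma~\ref{seeds}(2). Proposition~\ref{quotient} gives (5) and the preservation of
torsion-freeness.

Let $B$ be a classifying space for $G$. Form $B'$ by taking its wedge with the chosen complex for $Q*Q*Q$ and
attaching a $2$-cell for each relator. By Lemma~\ref{windmill}, as in the proof of Proposition~\ref{quotient}, the
universal cover $\widetilde{B'}$ is contractible. This completes (4). The preimage $\widehat B$ of $B$ in
$\widetilde{B'}$ is a classifying space for $J$, so $\HH_p(J)=\HH_{p+1}(\widetilde{B'},\widehat B)$ for $p\ge1$. The
relative chain complex is a map $C_2\to C_1$ of free $\Z G'$-modules, and $C_1$ has basis $T$. For $s\in T$, the
boundary of the corresponding cell in the first row is a unit multiple of $s$. So the kernel is free, which proves
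(3).
\end{proof}

\begin{lem}\label{homology}
Let $N\le N'$ be normal subgroups of $P$ and put $J=N'/N$. Suppose that $\HH_p(N)$ is a free $\Z[P/N]$-module for
$p=1,2$, and that $\HH_p(N)=\HH_p(J)=0$ for $p\ge3$. Then $\HH_p(N')=0$ for $p\ge3$, and there is an exact sequence
of $\Z[P/N']$-modules
\[
0\to\HH_2(N)_J\to\HH_2(N')\to\HH_2(J)\to\HH_1(N)_J\to\HH_1(N')\to\HH_1(J)\to0.
\]
\end{lem}
\begin{proof}
The modules $\HH_p(N)$ with $p\ge1$ are free over $\Z J$. So the second page of the Lyndon--Hochschild--Serre
spectral sequence is concentrated on the two axes.
\end{proof}

We can now assemble the groups.

\begin{mainagain}
Every non-elementary torsion-free hyperbolic group $\Gamma$ has quotients $G_A$, $G_B$ and $G_C$ which are Tarski
monsters, are not finitely presented, and satisfy the following.
\begin{enumerate}
\item[(A)] $G_A$ is torsion-free and of type $\FP$. If $\Gamma$ has a finite two-dimensional classifying space, then
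$G_A$ has cohomological dimension two.
\item[(B)] $G_B$ is torsion-free and of type $\FP_2$, but is not of type $\FP_3(k)$ for any $k$.
\item[(C)] $G_C$ is periodic and of type $\FP_2$.
\end{enumerate}
\end{mainagain}

\begin{proof}
Apply Proposition~\ref{renewal} to $\Gamma$, with $M=\Gamma$ and $\cS=\varnothing$, and call the result $P$. It is
torsion-free and hyperbolic, so it has a finite classifying space $B$, which we take to be two-dimensional if $\Gamma$
has one of that kind. Enumerate the elements of $P$, and also the pairs of elements.

\emph{The construction.}
We build normal subgroups $1=N_0\le N_1\le\cdots$ of $P$ such that $G_n=P/N_n$ lies in $\cH$ and has a faithful family
of three seeds certified over $P$. This holds for $n=0$. We pass from $G_n$ to $G_{n+1}$ in three moves.

The first move is made only in case (C). Take the first element of $P$ whose image has infinite order. By
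Lemma~\ref{seeds}(1), two of the seeds avoid this image. Discard the third, and use Lemma~\ref{relators}(1) to pass to
a quotient in which the element has finite order. The two seeds remain faithful by Lemma~\ref{seeds}(2).

For the second move, take the first pair whose images generate a proper non-elementary subgroup $M$ of the current
group. Such a pair exists, since that group contains a non-abelian free group. Choose $g\in M$ of infinite order. At
least two seeds remain, so one of them, say $\sigma$, avoids $g$. Apply Proposition~\ref{renewal} with
$\cS=\{\sigma\}$. We obtain $G_n'=P/N_n'$ and a faithful family consisting of $\sigma$, which is still certified over
$P$, and three new seeds, which are certified over $G_n'$.

For the third move, note that $\HH_1(N_n')$ is a finitely generated $\Z G_n'$-module, because $G_n'$ is finitely
presented. Apply Proposition~\ref{surfaces} to $\sigma$ and a generating sequence $z_1,\dots,z_k$ of this module, and
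let $G_{n+1}=G_n'/J$ be the quotient. The three new seeds remain faithful. The transgression
$\HH_2(J)\to\HH_1(N_n')_J$ is onto, so by the five-term exact sequence the map $\HH_1(N_n')\to\HH_1(N_{n+1})$ is zero.
That is,
\begin{equation}\label{perfect}
N_n\le N_n'\le[N_{n+1},N_{n+1}].
\end{equation}
Hence $G_n'\to G_{n+1}$ factors through an epimorphism $G_n'\to P/[N_{n+1},N_{n+1}]$. Composing with it, we see that
the three new seeds in $G_{n+1}$ are certified over $P$. This completes the inductive step.

In cases (A) and (B) we arrange that $G_n\to G_{n+1}$ preserves the centralisers of the images of the first $n$
elements of $P$. This is possible by Propositions~\ref{renewal}(5) and~\ref{quotient}(4). Put $N=\bigcup N_n$ and
$G=P/N$.

\emph{The subgroups of $G$.}
In cases (A) and (B) every $G_n$ is torsion-free, and hence so is $G$. In case (C) every element eventually has finite
order, and all three moves preserve centralisers of elements of finite order. So in every case the centraliser of a
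non-trivial element of $G$ is the image of its centraliser in some $G_n$, and is therefore cyclic.

A pair chosen in the second move generates all later groups, and is never chosen again. So a pair that does not
generate $G$ eventually generates an elementary subgroup, which is cyclic by Lemma~\ref{elementary}. Thus every proper
subgroup of $G$ is abelian. If it is non-trivial, it lies in a cyclic centraliser, so it is cyclic.

If $G$ were finitely presented, it would equal some $G_n$, which has non-cyclic proper subgroups. So $G$ is not finitely
presented, and in particular is neither finite nor virtually cyclic. A proper non-trivial normal subgroup would be
cyclic, so its centraliser would be cyclic and of finite index. Hence $G$ is simple.

\emph{Finiteness properties.}
Let $C_*$ be the cellular chain complex of the cover of $B$ corresponding to $N$. It is a finite complex of finitely
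generated free $\Z G$-modules, and its homology is $\HH_*(N)$. By \eqref{perfect} the group $N$ is perfect. So
$C_2\to C_1\to C_0\to\Z\to0$ is exact, and $G$ is of type $\FP_2$. This finishes case (C).

In cases (A) and (B) we choose the $z_j$ so that each of the kernels $N_n$ and $N_n'$ has free $\HH_1$ and $\HH_2$ over
the group ring of the corresponding quotient, and has no higher homology. This holds for $N_0=1$. If it holds for $N_n$,
then by Lemma~\ref{homology} and Proposition~\ref{renewal}(3) it holds for $N_n'$, and
$\HH_2(N_n')=\Z G_n'\otimes_{\Z G_n}\HH_2(N_n)$. In case (A), let $z_1,\dots,z_k$ be a basis of $\HH_1(N_n')$. In case
(B), take a basis followed by one extra term $0$. By Proposition~\ref{quotient}(4), $\HH_1(J)$ is free, $\HH_2(J)$ is
free on the $k$ fundamental classes, and $\HH_p(J)=0$ for $p\ge3$. So the transgression is an isomorphism in case (A),
and is onto with kernel $\Z G_{n+1}$ in case (B). Lemma~\ref{homology} now gives $\HH_1(N_{n+1})\cong\HH_1(J)$, the
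vanishing of the higher homology, and
\[
\HH_2(N_{n+1})\cong
\begin{cases}
\Z G_{n+1}\otimes_{\Z G_n}\HH_2(N_n)&\text{in case (A),}\\
\bigl(\Z G_{n+1}\otimes_{\Z G_n}\HH_2(N_n)\bigr)\oplus\Z G_{n+1}&\text{in case (B),}
\end{cases}
\]
compatibly with the maps induced by inclusion.

Homology commutes with direct limits. In case (A), therefore, $N$ is acyclic and $C_*$ is a finite free resolution of
$\Z$. So $G$ is of type $\FP$, and has cohomological dimension at most $\dim B$. Since $G$ is not free, its dimension is
at least two by Stallings' theorem. In case (B), $\HH_2(N)$ is a free $\Z G$-module of infinite rank. For any non-zero
commutative ring $k$, the complex $k\otimes C_*$ is then a partial free resolution of $k$ up to degree two, whose module
of $2$-cycles is not finitely generated. By Schanuel's lemma, $G$ is not of type $\FP_3(k)$.
\end{proof}

\end{document}
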